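\documentclass[a4paper]{article}
\usepackage{theorem,amsmath,amssymb}
\usepackage[small]{titlesec}
\theoremstyle{change} \allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SSp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\OF}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\AI}{\mathcal{AI}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wdeg}{\widehat{\deg}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}\par\medskip}

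\newtheorem{theorem}{Theorem.}[section]
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{proposition}[theorem]{Proposition.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large Central derivatives of $L$-functions for $\GSp_4\times\GL_2$\\[0.5ex]
and special cycles on Picard modular surfaces}

\vspace{4ex}
\begin{minipage}{0.9\textwidth}
{\small {\sc Abstract.} Furusawa's integral has been used to prove the algebraicity of
critical values of the degree $8$ $L$-function $L(s,\pi\times\tau)$ of
$\GSp_4\times\GL_2$. We treat the case where $\tau$ has complex multiplication and the
$L$-function has a zero of odd order at the center. The result is a formula of
Gross--Zagier type. Up to a power of $\pi$ and a non-zero algebraic number,
$L'(1/2,\pi\times\tau)$ is a period of a generating series of arithmetic intersection
numbers on a Picard modular surface. Both conductors are arbitrary, and all weights in
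Furusawa's range are allowed. The imaginary quadratic field is required to split at $2$
and to carry a Bessel model of $\pi$.}
\end{minipage}
\end{center}

\section{Introduction}
Let $\pi=\otimes\pi_v$ and $\tau=\otimes\tau_v$ be cuspidal automorphic representations
of $\GSp_4(\A)$ and $\GL_2(\A)$ generated by holomorphic forms, where $\A$ denotes the
adeles of $\Q$. The integral representation of Furusawa \cite{Fu} has led to many cases of
Deligne's conjecture for $L(s,\pi\times\tau)$; see \cite{Fu}, \cite{PS}, \cite{Sa1},
\cite{Mo} and \cite{ZL}. For example, Pitale and Schmidt \cite{PS} take forms of a common
weight $l$, allow $\tau$ to have high conductor, and show that
$L(\frac l2-1,\pi\times\tau)$ is an algebraic multiple of $\pi^{5l-8}$ times the two
Petersson norms. Such results say nothing about the leading term at a central zero. There
one expects heights of cycles to appear, as in the formula of Gross and Zagier \cite{GZ}.
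We prove a formula of this kind.

Let $\pi$ have trivial central character and weight $(k_1,k_2)$ with $k_1\geq k_2\geq3$,
and assume that it is tempered. Let $L$ be an imaginary quadratic field in which $2$
splits, and assume that $\pi$ has a global Bessel model for some character $\Lambda$ of
$\A_L^\times$. Let $\tau=\AI(\chi)$ be induced from a Hecke character $\chi$ of $L$ that is
trivial on $\A^\times$, and suppose that the weight $l$ of $\tau$ lies in Furusawa's range
\begin{equation}\label{range}
 k_1-k_2+3\leq l\leq k_1+k_2-3.
\end{equation}

The geometric objects are the special cycles of Kudla and Rapoport on integral models of
the Picard modular surfaces of $L$. Their arithmetic degrees form a generating series
\begin{equation}\label{theta}
 \Theta_\varphi(Z)=c_K^{-1}\sum_{\det T\neq0}\wdeg_T(Y,\varphi)\,e^{2\pi i\,\tr(TZ)}
\end{equation}
on the hermitian upper half space of degree $3$. Here $Y$ is the imaginary part of $Z$,
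$\varphi$ is a weight function, and $c_K$ is a volume constant. The surfaces have level
structure only at split primes. An \emph{arithmetic kernel} is an automorphic form
$\cK=Xu\cK_\varphi$, where $\cK_\varphi$ is the adelization of $\Theta_\varphi$, $u$ is an
element of the Siegel parabolic at the non-split primes, and $X$ is a raising operator; see
Section \ref{kernel-sec}. Let $\cP(\cK,\phi,f)$ be its integral against
$\bar\phi\otimes\bar f$, for holomorphic forms $\phi\in\pi$ and $f\in\tau$.

The geometry leaves little freedom in the choice of local vectors. Our local result says
that it leaves enough.

\medskip
{\bf Theorem 1.} \emph{At every place $v$, the local integral $Z_v(s)$ defined in
(\ref{local}) is holomorphic at $s=0$, and it is non-zero there for a section of the kind
that occurs in an arithmetic kernel.}

\medskip
The precise statement is Theorem \ref{main-local}. The main result is global.

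\medskip
{\bf Theorem 2.} \emph{Suppose that $L(s,\pi\times\tau)$ has odd order at $s=1/2$. For
every arithmetic kernel $\cK$, all $\phi$ and $f$ as in Section \ref{global-sec}, and
every large enough finite set of places $\Sigma$,
\begin{equation}\label{main}
 \cP(\cK,\phi,f)=\frac{(L^\Sigma)'(\frac12,\pi\times\tau)}
 {L^\Sigma(1,\epsilon)\,\zeta^\Sigma(2)\,L^\Sigma(3,\epsilon)}\prod_{v\in\Sigma}Z_v(0),
\end{equation}
where $\epsilon$ is the quadratic character of $L$. Moreover, one can choose $\varphi$,
$X$, $\phi$, $f$ algebraic, and $u$, such that
\begin{equation}\label{main-alg}
 (L^\Sigma)'(\tfrac12,\pi\times\tau)=C\,\pi^{(k_1+k_2+l+5)/2}\,\cP(\cK,\phi,f),
 \qquad C\in\bar\Q^\times.
\end{equation}}

In particular, the zero is simple if and only if some arithmetic kernel has a non-zero
component along $\pi\otimes\tau$. Under a local condition of Heegner type the zero is
automatic, and the kernel can be made simpler.

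\medskip
{\bf Theorem 3.} \emph{Suppose that
\begin{equation}\label{heegner}
 \chi_p=\Lambda_p\quad\text{and}\quad\Lambda_p^2=1
\end{equation}
at every prime $p$ that does not split in $L$. Then $L(\frac12,\pi\times\tau)=0$, and the
conclusions of Theorem 2 hold. If $k_1=k_2=l=3$, then
\begin{equation}\label{classical}
 (L^\Sigma)'(\tfrac12,\pi\times\tau)=\pi^7\sum_i\langle\vartheta_i,\phi_i\otimes f_i\rangle
\end{equation}
is a finite sum of Petersson products. Here $\phi_i$ and $f_i$ are classical cusp forms in
$\pi$ and $\tau$ with algebraic Fourier coefficients, and $\vartheta_i$ is a rational
translate of the generating series (\ref{heights}) of height pairings between special
$0$-cycles and special divisors, restricted to the Siegel half space.}

\medskip
Note that $l=3$ is the weight for which the point $\frac l2-1$ of \cite{PS} is the center,
and that then $5l-8=7$. The hypotheses can always be met when $\pi$ has scalar weight and
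all $\pi_p$ are generic: there are then infinitely many admissible $L$, and for each of
them characters $\chi$ of arbitrarily high conductor satisfying (\ref{heegner})
(Proposition \ref{existence}). By \cite{We}, this covers every Siegel cuspidal eigenform of
full level that is not a Saito--Kurokawa lift.

We now compare with earlier work. Derivative formulas in degree $8$ are also provided by the
arithmetic inner product formula of Li and Liu \cite{LL} for $\mathrm U(2,2)$. That formula
requires a totally real base field other than $\Q$, the minimal weight, and mild
ramification at non-split places. Qiu \cite{Qi} obtains a period statement without the last
condition. General weights and conductors are treated for $\mathrm U(1,1)$ by Y.~Liu
\cite{YL2}, where the higher rank case is a conjecture. Our formula is closer in spirit to
that of Bruinier, Howard and Yang \cite{BHY} for $\GL_2\times\GL_2$, since the motive of
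$\pi\times\tau$ is not realized on the surface. Accordingly, our intersection numbers are
not Beilinson--Bloch heights on that motive, and we make no claim about its Chow or Selmer
groups. In higher weight we differentiate (\ref{theta}); we do not construct cycles with
coefficients.

The proof rests on two known identities. One is the arithmetic Siegel--Weil formula for
non-singular coefficients \cite{LZ}, \cite{HLSY}, \cite{YL1}. The other is the combination
of Furusawa's integral with Garrett's pullback formula \cite{Sa1}, \cite{ZL}. The idea of
inserting an incoherent Eisenstein series into an integral representation is due to Gross,
Zagier and Kudla \cite{GZ}, \cite{GK}, \cite{Ku}, and the use of support conditions at
auxiliary split primes is adapted from \cite{YL1}, \cite{LL}. What is new is the
observation that the two identities fit together when $\tau$ is dihedral, the local
theorem, and the matching of signs.

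Section \ref{prelim-sec} fixes notation, and Section \ref{kernel-sec} constructs the
kernels. The local integrals are studied in Section \ref{local-sec}, and the outcome is
collected in Section \ref{main-local-sec}. Theorems 2 and 3 are proved in Section
\ref{global-sec}. In Section \ref{exist-sec} we show that the required Bessel models exist.

\section{Preliminaries}\label{prelim-sec}
\begin{enumerate}
\item Let $L=\Q(\Delta)$, where $\Delta=\sqrt{-D}$ and $-D\equiv1\bmod8$ is a fundamental
discriminant. Let $N$ be the norm and $\epsilon$ the quadratic character of $L/\Q$. Let
$\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. Fix a Hecke
character $\xi$ of $L$ with $\xi|_{\A^\times}=\epsilon$ and $\xi_\infty(z)=(\bar z/|z|)^3$.

\item Let $G_n=\{g\in\GL_{2n}(L):gJg^*=\mu(g)J\}$, where $J=\mat{}{1_n}{-1_n}{}$. It acts
on row vectors, with basis $e_1,\dots,e_n,f_1,\dots,f_n$. Let $U_n=\ker\mu$. The Siegel
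parabolic $P_n$ of $U_n$ is generated by $m(a)=\diag(a,a^{*-1})$ and $n(b)=\mat1b{}1$. For
$h\in G_2$ and $g\in G_1$ with the same multiplier, let $\iota(h,g)\in G_3$ be their direct
sum, with $g$ acting on $e_3,f_3$. This also embeds $U_2$ in $U_3$. Set
$$
 H=\GSp_4\subset G_2,\qquad G'=\{(h,g)\in H\times G_1:\mu(h)=\mu(g)\}.
$$
A superscript $+$ on a group means that the multiplier is a norm. Let $Q\subset G_2$ be the
stabilizer of $Lf_1$. An element $q\in Q$ acts on $f_1$ by a scalar $d(q)$, and on
$f_1^\perp/Lf_1$ by an element $q_0\in G_1$.

\item Let $\alpha=\frac{1+\Delta}2$, $S=\mat{N\alpha}{1/2}{1/2}{1}$ and
$\eta=m(\mat1{}\alpha1)$. Let $R=T_SU\subset H$ be the Bessel subgroup attached to $S$, as
in \cite{Fu}, \cite{PS}. Then $H\cap\eta^{-1}Q\eta=AR$, where $A=\{\diag(y,y,1,1)\}$, and
$Q\eta H$ is open in $G_2$. We identify $T_S$ with $L^\times$ by
$t\mapsto d(\eta t\eta^{-1})$, and set $\theta(n(b))=\psi(\tr(Sb))$.

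\item Let $\pi$ be cuspidal on $H(\A)$ with trivial central character. We make two
assumptions.
\begin{description}
 \item[Assumption 1:] Every $\pi_p$ is tempered, and $\pi_\infty$ is the holomorphic
 discrete series of weight $\rho=\det^{k_2}\otimes\Sym^{k_1-k_2}$, with $k_2\geq3$.
 \item[Assumption 2:] $\pi$ has a global Bessel model for the character
 $\Lambda\otimes\theta$ of $R(\A)$.
\end{description}
By \cite{FM}, Assumption 2 amounts to local conditions together with
$L(\frac12,\pi\times\AI(\Lambda))\neq0$; we will not use this. It implies
$\Lambda_\infty(z)=(z/\bar z)^{i_0}$ with $2|i_0|\leq k_1-k_2$.

\item Let $\chi$ be a Hecke character of $L$, trivial on $\A^\times$, with
$\chi_\infty(z)=(z/\bar z)^j$. Assume that $l=2j+1$ satisfies (\ref{range}). The
representation $\tau=\AI(\chi)$ has central character $\epsilon$. We extend it to
$G_1(\A)=\A_L^\times\GL_2(\A)$ with central character $\xi\Lambda$. At a non-split place,
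$\tau_v$ restricted to $U_1$ is a sum $\tau_v^+\oplus\tau_v^-$ of two irreducible
representations, where the Whittaker functions in $\tau_v^\pm$ are supported on
$\epsilon_v(\mu(g))=\pm1$. The Whittaker expansion gives the following fact.
\begin{equation}\label{support}
\parbox{0.8\linewidth}{If $f=\otimes w_v$ with $w_v\in\tau_v^{\sigma_v}$ at all non-split
$v$, and $\prod\sigma_v=1$, then $f$ is supported on $G_1(\Q)G_1(\A)^+$.}
\end{equation}

\item Let $I(s)=\otimes I_v(s)$ be the space of $K$-finite functions on $G_3(\A)$ with
$$
 \Phi(pg)=\xi(\det d)\,|\mu(p)^3/N(\det d)|^{s+3/2}\,\Phi(g),\qquad p=\mat**{}d.
$$
Such a section is determined by its restriction to $U_3$. The Eisenstein series
$E(g,s,\Phi)$ of a holomorphic section is holomorphic at $s=0$.

For a hermitian space $V_v$, let $\omega$ be the Weil representation of $U_n$ on Schwartz
functions on $V_v^n$. We use the splitting character $\xi_v$ in odd dimension and the
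trivial one in even dimension. If $\dim V_v=3$ and $T(x)$ is the Gram matrix, then
$$
 \omega(n(b)m(a))\varphi(x)=\psi(\tr(bT(x)))\,\xi(\det a)\,|N\det a|^{3/2}\varphi(xa).
$$
The sections $\Phi_\varphi(g)=\omega(g)\varphi(0)$ form a subspace $\cR(V_v)$ of $I_v(0)$.
We use the following facts from \cite{KS}. If $p$ splits, then $\cR(V_p)=I_p(0)$. If not,
then $I_p(0)$ is the sum of the two inequivalent irreducible $U_3$-modules $\cR(V_p)$.
These are distinguished by the matrices $T$ that $V_p$ represents, so an element whose
multiplier is not a norm interchanges them.

\item Let $J_v(s)$ be the space of functions $F:G_2(\Q_v)\to\bar\tau_v$ with
$$
 F(qh)=\xi(d(q)\det q_0)\,|\mu(q)/Nd(q)|^{s+3/2}\,\bar\tau_v(q_0^\dagger)F(h),
$$
where $\dagger$ is conjugation by $\diag(1,-1)$. Let $W_F$ be the composition of $F$ with
the conjugate of the $\psi$-Whittaker functional. Choose $\delta\in U_3(\Q)$ taking
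$\langle f_1,f_2,f_3\rangle$ to $\langle f_1,e_2+e_3,f_2-f_3\rangle$. For
$\Phi\in I_v(s)$, $w\in\tau_v$, and $B$ in the Bessel model of $\pi_v$, set
\begin{align}
 F(h)&=\int\limits_{g\in G_1(\Q_v),\ \mu(g)=\mu(h)}\Phi(\delta\iota(h,g))\,
  \overline{\tau_v(g)w}\,dg,\qquad F\in J_v(s),\label{doubling}\\
 Z_v(s)=Z_v(s,\Phi,B,w)&=\int\limits_{R(\Q_v)\backslash H(\Q_v)}
  W_F(\eta h)\,\overline{B(h)}\,dh.\label{local}
\end{align}
The form $Z_v$ is $G'(\Q_v)$-invariant. By Theorem 2.1.1 of \cite{ZL}, for factorizable
data unramified outside $\Sigma$,
\begin{equation}\label{basic}
 Z(s,\Phi):=\int\limits_{\A^\times G'(\Q)\backslash G'(\A)}E(\iota(h,g),s,\Phi)\,
 \overline{\phi(h)f(g)}\,d(h,g)=\cL(s)\prod_{v\in\Sigma}Z_v(s),
\end{equation}
where
$$
 \cL(s)=\frac{L^\Sigma(s+\frac12,\pi\times\tau)}
 {L^\Sigma(2s+1,\epsilon)\,\zeta^\Sigma(2s+2)\,L^\Sigma(2s+3,\epsilon)}.
$$
We have used that $\pi$ and $\tau$ are self-dual and that $\tau\otimes\epsilon\cong\tau$.

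\item Compact open subgroups are given rational volumes. At infinity, connected compact
groups have volume $1$, $U(\R)$ has Lebesgue measure, and the half spaces have the measures
$\det(Y)^{-3}dX\,dY$ and $y^{-2}dx\,dy$. Holomorphic forms with algebraic Fourier
coefficients are called \emph{algebraic}. They form a $\bar\Q$-structure stable under the
finite adelic group \cite{Sh3}. Replacing $\pi$ by an isomorphic copy that satisfies
Assumption 2, we may assume that it is generated by algebraic forms. The Bessel and
Whittaker models at finite places are then spanned by $\bar\Q$-valued functions.
\end{enumerate}

\section{The arithmetic kernel}\label{kernel-sec}
Let $\V=(V_v)$ be a family of three-dimensional hermitian spaces. We assume that $V_\infty$
is positive definite, and that $V_p$ contains a unimodular lattice $M_p$ at each non-split
$p$. This determines $V_p$ at inert primes, while both classes are allowed at $p\mid D$.
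The family is \emph{incoherent} if $\prod\epsilon_v(\det V_v)=-1$, and \emph{coherent}
otherwise.

Fix three split primes $p_1,p_2,p_3$ at which $\xi$ is unramified, and a prime $\p_i$ of
$L$ above each. A Schwartz function on $V_{p_i}^3$ is \emph{regular} if the
$\p_i$-components of every triple in its support are linearly independent. This condition
is preserved by $P_3$. Let $\cS$ be the space of Schwartz functions on $\V_f^3$ that are
regular at the $p_i$ and equal to $1_{M_p^3}$ at all non-split $p$. For $\varphi\in\cS$ let
$\Phi_\varphi$ be the standard section attached to $\varphi$ and the Gaussian at infinity.
Its archimedean component at $s=0$ is $\Phi^0(\mat abcd)=\det(ci+d)^{-3}$.

\begin{lemma}\label{bigcell}
 The sections $\Phi_\varphi\in I_{p_i}(0)$ with $\varphi$ regular are exactly the sections
 supported in the big cell $P_3JP_3$.
\end{lemma}
{\bf Proof:} On a smaller cell, $\Phi_\varphi$ is an integral of a $P_3$-translate of
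$\varphi$ over triples with $x_3=0$, so it vanishes. On the big cell,
$b\mapsto\Phi_\varphi(Jn(b))$ is a multiple of the Fourier transform of the push-forward of
$\varphi$ under $x\mapsto T(x)$. This map is a surjective submersion on the triples with
independent $\p_i$-components. Hence every Schwartz function of $b$ occurs.\qed

\begin{lemma}\label{singular}
 Let $\Phi$ be a holomorphic section supported in the big cell at $p_1,p_2,p_3$. For
 singular $T$ and $g\in U_3(\R)$, the Fourier coefficient $E_T(g,s,\Phi)$ vanishes to order
 at least $2$ at $s=0$.
\end{lemma}
{\bf Proof:} We may assume that $\Phi$ is factorizable. As soon as one component is
supported in the big cell, $E_T$ is the product of the local Whittaker integrals
$W_{T,v}(s)$. The three factors at the $p_i$ are holomorphic. Let $A(s)$ be the product of
all the others.

Let $r<3$ be the rank of $T$. For a suitable Levi translate of the spherical section at
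$p=p_i$, the local integral is, up to an exponential factor,
$$
 \prod_{a=0}^{2-r}\zeta_p(2s-a)\Big/\prod_{a=1}^3\zeta_p(2s+a);
$$
see Sections 13 and 19 of \cite{Sh2}. This has a pole at $s=0$. Use such translates at
$p_2$ and $p_3$, and at $p_1$ use a big cell section with $W_{T,p_1}=1$. The new Fourier
coefficient $A(s)W_{T,p_2}(s)W_{T,p_3}(s)$ is holomorphic at $0$. Thus $A$ has at least a
double zero there.\qed

For the rest of this section let $\V$ be incoherent. Then $E(g,0,\Phi)=0$ on $U_3(\A)$
whenever $\Phi(0)\in\cR(\V)=\otimes\cR(V_v)$. Also, $\V_f$ is the finite part of a global
space of signature $(2,1)$. Its Shimura variety is a Picard modular surface. Choose a level
$K$ that fixes $\varphi$, is the stabilizer of $M_p$ at non-split $p$, and is a principal
congruence subgroup at split $p$. Let $\mathcal M_K$ be the regular model over $\OF_L$ used
in \cite{HLSY}. For a non-singular hermitian matrix $T$ of size $3$, let
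$\wdeg_T(Y,\varphi)$ be the arithmetic degree of the special cycle $\mathcal Z(T,\varphi)$.
This is the sum of the intersection multiplicities of three special divisors along
$\mathcal Z(T,\varphi)$, weighted by logarithms of primes, and of the integral of the star
product of Kudla's Green functions. We quote the following from Section 1.3 of \cite{HLSY}.
It includes the results of \cite{LZ} at inert primes and of \cite{YL1} at infinity.

\begin{theorem}\label{ASW}
 There is an explicit constant $c_K\neq0$, independent of $\varphi$, with the following
 property. For non-singular $T$, the $T$-th Fourier coefficient of the classical weight $3$
 form attached to
 $$
  \cK_\varphi(g):=\frac d{ds}\Big|_{s=0}E(g,s,\Phi_\varphi)+E(g,0,\Phi_\varphi^\sharp),
  \qquad g\in U_3(\A),
 $$
 equals $c_K^{-1}\wdeg_T(Y,\varphi)$. Here $\Phi_\varphi^\sharp$ is a linear combination of
 sections obtained from $\Phi_\varphi$ by changing the component at one prime dividing $D$,
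 in a way that does not depend on $\varphi$.
\end{theorem}
The cited statement concerns those $T$ that fail to be represented at exactly one place.
That place is not $2$, since $2$ splits. For the other non-singular $T$ both sides are zero.
By Lemmas \ref{bigcell} and \ref{singular} there are no singular terms, so the classical
form attached to $\cK_\varphi$ is the series $\Theta_\varphi$ in (\ref{theta}).

An \emph{arithmetic kernel} is a right translate
$$
 \cK=Xu\cK_\varphi,
$$
where $\varphi\in\cS$ is factorizable, $X$ is in the enveloping algebra of $U_3(\R)$, and
$u\in P_3(\A_f)$ is trivial at the split primes. Its \emph{section} is
$\Phi_\cK=Xu\Phi_\varphi$. We extend $\cK$ to $G_3(\A)^+=\A_L^\times U_3(\A)$ by the central
character $\xi^3$.

Translation by $P_3(\A_f)$ does not lead outside the series (\ref{theta}). If
$t\in P_3(\A_f)$ is trivial at the non-split primes, then
\begin{equation}\label{split-translate}
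 t\cK_\varphi=\cK_{\omega(t)\varphi}.
\end{equation}
Indeed, $t\Phi_\varphi-\Phi_{\omega(t)\varphi}$ is $s$ times a section whose value at $0$
lies in $\cR(\V)$. Next, $P_3(\Q)$ is dense in the restricted product of the $P_3(\Q_p)$
over the non-split $p$. If $\gamma\in P_3(\Q)$ is close to $u$ there, then automorphy and
(\ref{split-translate}) give
\begin{equation}\label{rational-translate}
 (u\cK_\varphi)(g_\infty)=\cK_{\varphi'}(\gamma^{-1}g_\infty)\qquad
 \text{for some }\varphi'\in\cS.
\end{equation}
If $u\in P_2$, we can take $\gamma\in P_2(\Q)$.

Finally, every element of $\cS$ is a sum of products $\varphi=\varphi'\otimes\varphi''$ on
$\V_f^2\times\V_f$ that lie in $\cS$. For such a product,
\begin{equation}\label{heights}
 \Theta_\varphi(\diag(Z',z))=c_K^{-1}\sum_{T',\,t}
 \big\langle\widehat{\mathcal Z}(T',\varphi'),\widehat{\mathcal Z}(t,\varphi'')\big\rangle\,
 e^{2\pi i(\tr(T'Z')+tz)},
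\end{equation}
where the bracket is the sum of $\wdeg_T$ over all non-singular $T$ with diagonal blocks
$T'$ and $t$. This is the sum of the local intersection numbers of a special $0$-cycle and a
special divisor, both equipped with Kudla's Green currents. No intersection points are lost
by omitting singular $T$. At any point of $\mathcal M_K$ some $p_i$ is invertible, so by
regularity the three special homomorphisms at that point are linearly independent.

\section{The local integrals}\label{local-sec}
\subsection{Step 1: Holomorphy at finite places}
\begin{lemma}\label{holomorphy}
 Let $p$ be any prime.
 \begin{enumerate}
  \item The integrals (\ref{doubling}) and (\ref{local}) converge absolutely and are
   holomorphic for $\mathrm{Re}(s)>-1/2$.
  \item The map (\ref{doubling}) is onto $J_p(0)$, and (\ref{local}) is not identically zero
   on $J_p(0)$.
  \item If $\Phi$, $B$ and $w$ are algebraic, then $Z_p(0)\in\bar\Q$.
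 \end{enumerate}
\end{lemma}
{\bf Proof:} i) If $p$ is non-split and $g$ lies in the Cartan double coset of $m(a)$ with
$|Na|\leq1$, then $\Phi(\delta\iota(h,g))\ll|Na|^{\mathrm{Re}(s)+3/2}$, and the coset has
volume $\ll|Na|^{-1}$. If $p$ splits, then $U_1=\GL_2$, and there is one such factor for
each elementary divisor. So $g\mapsto\Phi(\delta\iota(h,g))$ is integrable. Since $\tau_p$
is unitary, (\ref{doubling}) converges.

For (\ref{local}) we use the decomposition from Section 3 of \cite{Fu},
$$
 H(\Q_p)=\bigsqcup_{r\in\Z,\,m\geq0}R(\Q_p)\,h(r,m)\,H(\Z_p),\qquad
 h(r,m)=\diag(p^{2m+r},p^{m+r},1,p^m).
$$
The cell $(r,m)$ has volume $\ll p^{4m+3r}$ modulo $R$, and $B$ vanishes on it if $r$ is
very negative.

Let $B^-$ be the Borel subgroup of $H$ contracted by $b\mapsto h(r,m)^{-1}bh(r,m)$ for
$r,m\geq0$. The set $RB^-$ is open. Hence each element of a small compact open subgroup
$K_0$ is a product of a small element of $R$ and a small element of $B^-$. It follows that
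on the elements $h(r,m)k$, with $r,m\geq0$ and $k$ in a fixed compact set, the Bessel
functional may be replaced by its $K_0$-average. Thus $B$ agrees there with a matrix
coefficient of $\pi_p$, and temperedness gives
$$
 B(h(r,m)k)\ll p^{-2m-3r/2+\varepsilon(r+m)}.
$$
We have $\eta h(r,m)=h(r,m)\eta_m$, where $\eta_m=m(\mat1{}{p^m\alpha}1)$ is integral. Since
$\tau_p$ is tempered,
$$
 W_F(\eta h(r,m)k)\ll p^{-(2m+r)(\mathrm{Re}(s)+3/2)}\,p^{-r/2+\varepsilon r}.
$$
Therefore (\ref{local}) is dominated by
$\sum p^{-(2m+r)(\mathrm{Re}(s)+1/2-2\varepsilon)}$.

ii) The sections supported in the open orbit through $\delta$ form the representation
induced from $Q$ acting on $C_c^\infty(U_1)$. The map
$C_c^\infty(U_1)\otimes\bar\tau_p\to\bar\tau_p$ is onto, and induction is exact. This proves
the first claim. For the second, let $F$ be supported on $Q\eta K_0$, with
$K_0\subset H(\Q_p)$ small. The value $F(\eta)$ can be prescribed. Then (\ref{local}) is a
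non-zero multiple of an integral over $A$ of $\bar B$, a quasi-character, and the Kirillov
function of $F(\eta)$. Take $B(1)\neq0$, and let the Kirillov function be the
characteristic function of a small neighborhood of $1$.

iii) For standard sections, both (\ref{doubling}) and (\ref{local}) are Laurent series in
$p^{-s}$ whose coefficients are finite sums of algebraic terms. The first is a rational
function, being a doubling integral for $U_1$. So is the second, because $\eta_m\to1$ and
because matrix coefficients and Whittaker functions are exponential polynomials in each
large variable, by the theory of the Jacquet module. A rational function with algebraic
Laurent coefficients is defined over $\bar\Q$.\qed

\subsection{Step 2: Split primes}
\begin{lemma}\label{split}
 If $p$ splits, then $Z_p(0)\neq0$ for some section supported in the big cell.
\end{lemma}
{\bf Proof:} The flag variety $P_3\backslash U_3$ is the Grassmannian of $3$-planes $Y$ in
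$\Q_p^4\oplus\Q_p^2$. The group $G'$ acts through $\GSp_4\times\GL_2$. The $G'$-translates
of the big cell are the sets of planes transversal to $Y_2\oplus Y_1$, where
$Y_2\subset\Q_p^4$ is Lagrangian and $Y_1\subset\Q_p^2$ is a line.

Let $\mathcal C$ be the closed set of $Y$ with $Y\subset\Q_p^4$ or $Y\supset\Q_p^2$, and
suppose that $Y\notin\mathcal C$. Then there is a line $Y_1\not\subset Y$ such that $Y+Y_1$
projects onto $\Q_p^2$. The space $Y+Y_1$ meets $\Q_p^4$ in a plane, and every plane has a
Lagrangian complement $Y_2$. Thus the translates of the big cell cover the complement of
$\mathcal C$.

Suppose that the lemma is false. By invariance and a partition of unity, $Z_p(0)$ depends
only on $\Phi|_{\mathcal C}$. The subgroup $\SL_2\subset U_1$ fixes $\mathcal C$ pointwise,
so it acts trivially on these restrictions. But $\tau_p$ has no non-zero $\SL_2$-invariant
linear form. Hence $Z_p(0)$ vanishes identically, contradicting Lemma
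\ref{holomorphy}.\qed

\subsection{Step 3: Non-split primes}
Let $p$ be non-split, hence odd. Let $\OF$ be the ring of integers of $L_p$. Write $M=M_p$,
and let $\Phi_M$ be the section attached to $1_{M^3}$. Let $K_n'\subset U_n(\Q_p)$ be the
group generated by $m(\GL_n(\OF))$, the $n(b)$ with $\Delta b$ integral, and the elements
$$
 s_i:\quad e_i\mapsto\Delta^{-1}f_i,\quad f_i\mapsto-\bar\Delta e_i\qquad(1\leq i\leq n).
$$
\begin{lemma}\label{iwasawa}
 The group $K_n'$ is compact and open, and $U_n(\Q_p)=P_n(\Q_p)K_n'$. If $M'$ is any
 unimodular lattice, then $K_n'$ acts on $1_{M'^n}$ by a character. This character is
 trivial if $M'$ is a hyperbolic plane.
\end{lemma}
{\bf Proof:} The group preserves the lattice $\bigoplus(\OF e_i\oplus\Delta^{-1}\OF f_i)$.
Conjugating the $n(b)$ by $s_1\cdots s_n$ and using the Iwahori factorization, we see that it
contains the group $\Gamma_0$ of integral elements whose lower left block is zero modulo the
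maximal ideal. The usual Iwasawa decomposition and the Bruhat decomposition over the residue
field give $U_n=\bigcup_iP_n\,s_1\cdots s_i\,\Gamma_0$.

The elements $m(a)$ act on $1_{M'^n}$ through the splitting character, and the $n(b)$ act
trivially. The element $s_i$ acts by a Fourier transform in $x_i$, followed by
$x_i\mapsto x_i\Delta^{-1}$. Since $\Delta$ generates the different, the Fourier transform of
$1_{M'}$ is a multiple of $1_{\Delta^{-1}M'}$. So $s_i$ acts by a scalar of absolute value
$1$. For a hyperbolic plane the Weil index and the splitting character are trivial, so the
scalar is positive.\qed

In particular, the $P_3$-translates of $\Phi_M$ span $\cR(V_p)$, and the $P_2$-translates of
$\Phi_M$ span a $U_2$-stable space. The next lemma shows that under (\ref{heegner}) this
smaller space is enough, however ramified $\pi_p$ may be.

\begin{lemma}\label{heegner-lemma}
 Assume (\ref{heegner}) at $p$, and let $\sigma=\epsilon_p(-\det V_p)$. Then
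 $Z_p(0,u\Phi_M,B,w)\neq0$ for some $u\in P_2(\Q_p)$, some $B$ and some
 $w\in\tau_p^\sigma$.
\end{lemma}
{\bf Proof:} We have $\chi_p=\Lambda_p=\nu\circ N$ with $\nu^2=1$, so $\tau_p$ is the
principal series $\nu\times\nu\epsilon$. Write $m(a)=\bar a^{-1}\diag(Na,1)$. The inducing
character takes the value $(\xi\Lambda)(\bar a)^{-1}\Lambda(a)=\xi(a)$ on this element. Hence
$\tau_p|_{U_1}=\mathrm{Ind}_{P_1}^{U_1}(\xi)$.

Write $M=M_1\oplus M_0$, with $M_0$ a hyperbolic plane and $M_1=\langle t\rangle$. Then
$\epsilon_p(t)=\sigma$. The function $w(g)=\omega(g)1_{M_1}(0)$ lies in $\mathrm{Ind}(\xi)$.
The $U_1$-module that it generates has Whittaker functionals only for the characters
$\psi(t'\,\cdot\,)$ with $t'\in tN(L_p^\times)$. Thus $w\in\tau_p^\sigma$.

We claim that the section $F$ obtained from $\Phi_M$ and $w$ is non-zero. The functional
$\varphi\mapsto\omega(\delta)\varphi(0)$ is a non-zero multiple of $\int\varphi(0,x,x)\,dx$.
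So, up to a non-zero constant, the value of $F(1)\in\overline{\mathrm{Ind}(\xi)}$ at the
identity is
$$
 \int\limits_{U_1}\langle\omega(g)1_M,1_M\rangle\,\overline{w(g)}\,dg
 =\int\limits_{L_p^\times}|Na|\int\limits_{\Q_p}\ \int\limits_{M\cap Ma^{-1}}
 \psi(b(x,x))\,dx\,db\,d^\times a.
$$
Here we used Lemma \ref{iwasawa}, which shows that the integrand on the left is right
$K_1'$-invariant. The two inner integrals give $c\min(1,|Na|^{-2})$, where $c>0$ is the
density of the isotropic cone in $M$. The total is positive, and the claim follows.

Let $J^\pm\subset J_p(0)$ consist of the sections whose restriction to $U_2$ takes values in
$\overline{\tau_p^\pm}$. These two spaces are $U_2$-stable, and $\diag(y,y,1,1)\in H$
interchanges them if $y$ is not a norm. We have $F\in J^\sigma$. Since
$\xi(\det m(a))=\xi(a)^2$, the restriction of $J_p(0)$ to $U_2$ is the principal series
induced from $\xi\otimes\xi$. By the theorem of Keys and Goldberg \cite{Go}, the $R$-group of
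a unitary principal series of $U_n$ is $(\Z/2)^d$, where $d$ is the number of distinct
inducing characters that restrict to $\epsilon$. Here $d=1$, so $J^+$ and $J^-$ are
irreducible.

Consequently the $P_2$-translates of $F$ span $J^\sigma$. The integral (\ref{local}) is
$H$-invariant, and it is non-zero on $J^+\oplus J^-$. Hence it is non-zero on
$J^\sigma$.\qed

\subsection{Step 4: The archimedean place}
We only use Bessel functions from the lowest $K$-type of $\pi_\infty$. They are supported on
$H(\R)^+$, where they are given by
\begin{equation}\label{arch-bessel}
 B_x(h)=\mu(h)^{(k_1+k_2)/2}\,\langle\rho(ci+d)^{-1}a_S,x\rangle\,
 e^{2\pi i\,\tr(S\,h\cdot i)},\qquad h=\mat**cd.
\end{equation}
Here $x$ runs through the space of $\rho$, and $a_S$ is an algebraic eigenvector of $T_S(\R)$
determined up to a scalar by $\Lambda_\infty$. Let $w\in\tau_\infty^+$ be the lowest weight
vector, with Kirillov function $y^{l/2}e^{-2\pi y}$. Set $e=(k_1+k_2-l-3)/2$, which is a
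non-negative integer by (\ref{range}).

\begin{lemma}\label{arch}
 For every holomorphic section $\Phi$, the integral $Z_\infty(s,\Phi,B_x,w)$ is holomorphic at
 $0$. There are algebraic $X$ and $x$ with
 $$
  Z_\infty(0,X\Phi^0,B_x,w)\in\pi^{5+e-k_1-k_2}\,\bar\Q^\times.
 $$
 If $k_1=k_2=l=3$, then $X=1$ works.
\end{lemma}
{\bf Proof:} The integral (\ref{doubling}) converges as in Lemma \ref{holomorphy}. On the
maximal compact subgroup, $F$ takes values in a finite-dimensional space of $K$-finite
vectors. With $Y=\mathrm{Im}(h\cdot i)$, we therefore have
$$
 W_F(\eta h)\ll\Big(\frac{\det Y}{\tr(SY)}\Big)^{\mathrm{Re}(s)+3/2},\qquad
 B_x(h)\ll\det(Y)^{3/2}e^{-\pi\tr(SY)}.
$$
The product is integrable against $\det(Y)^{-3}dY$ for $s$ near $0$.

\emph{Choice of the section.} Let $\p^+$ and $\p'^+$ be the spaces of raising operators of
$U_3(\R)$ and of $\SSp_4(\R)\times U_1(\R)$. The module $\cR(V_\infty)$ is the ring of
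$\mathrm U(3)$-invariants in the Fock model. This is a polynomial ring in nine generators, so
$X\mapsto X\Phi^0$ is an isomorphism $\Sym(\p^+)\to\cR(V_\infty)$. By unitarity, the vectors
killed by the lowering operators of the subgroup form a copy of
$\Sym(\p^+/\p'^+)\otimes\Phi^0$. Under the maximal compact subgroup of
$\SSp_4(\R)\times U_1(\R)$,
$$
 \p^+/\p'^+=\det\ \oplus\ (\mathrm{std}\otimes t_1)\ \oplus\ (\mathrm{std}\otimes t_2),
$$
where the characters $t_1,t_2$ have weight $1$ on $\mathrm{SO}(2)$ and weights $1,-1$ on the
center of $U_1(\R)$. Consider the summand
$$
 {\det}^{3+e}\otimes\Sym^{j-1+i_0}\otimes\Sym^{j-1-i_0}.
$$
It has weight $l$ on $\mathrm{SO}(2)$, and the center of $U_1(\R)$ acts by
$\xi_\infty\Lambda_\infty$. Since $2|i_0|\leq k_1-k_2\leq2j-2$, the Clebsch--Gordan rule shows
that it contains $\rho$. We obtain an embedding of $\pi_\infty^+\otimes\tau_\infty^+$ into
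$\cR(V_\infty)$, defined over $\bar\Q$. Here $\pi_\infty^+$ is the holomorphic discrete series
of $\SSp_4(\R)$. Let $\Phi_x$ be the image of $B_x\otimes w$, and let $F_x$ be the
corresponding section (\ref{doubling}). For $k_1=k_2=l=3$ we get $\Phi_x=\Phi^0$.

\emph{Non-vanishing.} For $h\in U_2(\R)$, the function $g\mapsto\Phi_x(\delta\iota(h,g))$ is
square integrable and generates $\tau_\infty^+$. So it is a matrix coefficient
$\langle\tau(g)w,w_h\rangle$, where we take $\langle w,w\rangle=1$. By Schur orthogonality,
\begin{equation}\label{schur}
 F_x(h)=\frac{4\pi}{l-1}\,\overline{w_h}.
\end{equation}
The orbit through $\delta$ is dense, so $F_x\neq0$. The orbit $Q\eta H$ is open and $F_x$ is
analytic, so $F_x(\eta h)\neq0$ for some $h\in\SSp_4(\R)$. Left translation of $h$ by $A^+$
runs through the Kirillov function of this vector. Hence $b_x(h):=W_{F_x}(\eta h)$ is not
identically zero on $H(\R)^+$.

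The functions $b_x$ transform under $R$ by $\Lambda\otimes\theta$, and they form the lowest
$K$-type of a copy of $\pi_\infty^+$. They therefore correspond to a holomorphic function
$a\,e^{2\pi i\,\tr(SZ)}$, with $a$ in the same $T_S(\R)$-eigenspace as $a_S$. That eigenspace
is a line. Thus $b_x=cB_x$ on $H(\R)^+$ with $c\neq0$, and
$$
 Z_\infty(0)=c\int\limits_{R(\R)\backslash H(\R)^+}|B_x(h)|^2\,dh\neq0.
$$

\emph{The power of $\pi$.} For algebraic $x$, the last integral is an algebraic multiple of
$$
 \int\limits_{Y>0}\langle\rho(Y)a_S,a_S\rangle\det(Y)^{-3}e^{-4\pi\tr(SY)}\,dY.
$$
The factor before the exponential is a homogeneous polynomial of degree $k_1+k_2-6$ with
algebraic coefficients. Differentiating
$\int e^{-4\pi\tr(SY)}dY=\frac\pi2(4\pi)^{-3}\det(S)^{-3/2}$ with respect to $S$, we find that
the integral lies in $\pi^{4-k_1-k_2}\bar\Q$.

The function $\Phi_x$ takes algebraic values at algebraic points. Write $\eta=qk$ with
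$q\in Q(\R)$ and $k$ in the maximal compact subgroup, both algebraic and both in the Siegel
Levi subgroup. Then $w_k$ is an algebraic combination of raised vectors of $w$. By
(\ref{schur}),
$$
 b_x(\diag(y,y,1,1))=\pi\,y^{(l+3)/2}\,P(\pi y)\,e^{-2\pi y\,\tr S}
$$
for a polynomial $P$ over $\bar\Q$. Comparison with (\ref{arch-bessel}) shows that $P$ is a
monomial of degree $e$. Hence $c\in\pi^{1+e}\bar\Q$.\qed

\section{Main local theorem}\label{main-local-sec}
\begin{theorem}\label{main-local}
 Let $\V$ be as in Section \ref{kernel-sec}, coherent or not. All $Z_v(s)$ are holomorphic at
 $0$. At each place there are algebraic data $\Phi_v,B_v,w_v$ of the following form with
 $Z_v(0)\neq0$.
 \begin{enumerate}
  \item At a split prime, $\Phi_p=\Phi_{\varphi_p}$, and $\varphi_p$ is regular if $p$ is one
   of the $p_i$.
  \item At a non-split prime, $\Phi_p=u_p\Phi_{M_p}$ with $u_p\in P_3(\Q_p)$, and
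   $w_p\in\tau_p^{\sigma_p}$ for some sign $\sigma_p$. If $p\mid D$ and the sign $\sigma_p$
   works for one choice of $V_p$, then $-\sigma_p$ works for the other.
  \item If (\ref{heegner}) holds at $p$, one can take $u_p\in P_2(\Q_p)$ and
   $\sigma_p=\epsilon_p(-\det V_p)$.
  \item At infinity, $\Phi_\infty=X\Phi^0$, and $B_\infty$ and $w_\infty\in\tau_\infty^+$ are of
   lowest weight.
 \end{enumerate}
 For these data, $Z_p(0)\in\bar\Q^\times$ and
 $Z_\infty(0)\in\pi^{5+e-k_1-k_2}\bar\Q^\times$.
\end{theorem}
{\bf Proof:} Part i) follows from Lemmas \ref{holomorphy}, \ref{split} and \ref{bigcell}.
Part iii) is Lemma \ref{heegner-lemma}, and part iv) is Lemma \ref{arch}. For ii), let
$V_p,V_p'$ be the two hermitian spaces. By Lemma \ref{holomorphy}, $Z_p(0)$ is non-zero on one
of the four pairs $(\cR(V_p),\tau_p^\pm)$, $(\cR(V_p'),\tau_p^\pm)$. An element of $G'(\Q_p)$
whose multiplier is not a norm changes both the space and the sign, and it preserves $Z_p(0)$.
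So either space can be used, with opposite signs. By Lemma \ref{iwasawa}, $\cR(V_p)$ is spanned
by the $u\Phi_{M_p}$. In all cases the algebraic vectors span the spaces in question, so the
data can be taken algebraic.\qed

\section{Global integral and central derivative of the $L$-function}\label{global-sec}
Let $\phi\in\pi$ and $f\in\tau$ be factorizable and of lowest weight at infinity, with $f$
supported on $G_1(\Q)G_1(\A)^+$. Such $f$ exist because $\tau$ is dihedral. For an arithmetic
kernel $\cK$ define
$$
 \cP(\cK,\phi,f)=\int\limits_{\A^\times G'(\Q)^+\backslash G'(\A)^+}
 \cK(\iota(h,g))\,\overline{\phi(h)f(g)}\,d(h,g).
$$
By the condition on $f$, the integral (\ref{basic}) is taken over the same domain. So it
depends only on the restriction of the Eisenstein series to $U_3(\A)$.

\begin{lemma}\label{derivative}
 If $L(\frac12,\pi\times\tau)=0$, then (\ref{main}) holds for all $\cK$, $\phi$ and $f$, the
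 local integrals being formed with $\Phi_\cK$.
\end{lemma}
{\bf Proof:} Let $\cK=Xu\cK_\varphi$. By the definition of $\cK_\varphi$,
$$
 \cP(\cK,\phi,f)=\frac d{ds}\Big|_{s=0}Z(s,\Phi_\cK)+Z(0,Xu\Phi_\varphi^\sharp).
$$
Apply (\ref{basic}) to both terms. We have $\cL(0)=0$, and all local integrals are holomorphic
at $0$. Hence the second term vanishes, and the first is $\cL'(0)\prod Z_v(0)$.\qed

Call a choice of $\V$ and of data as in Theorem \ref{main-local} \emph{good} if the data are
spherical outside $\Sigma$ and $\prod\sigma_p=1$. At inert primes outside $\Sigma$ we have
$\sigma_p=1$. For a good choice, $f=\otimes w_v$ has the required support by (\ref{support}),
and
$$
 Z(s,\Phi)=\cL(s)h(s),\qquad h\text{ holomorphic at }0,\quad h(0)\neq0.
$$
Good choices exist. Indeed, $D>1$, and by Theorem \ref{main-local} ii) we can change $V_p$ at
one prime $p\mid D$ to correct the product of the signs.

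\begin{lemma}\label{sign}
 Make a good choice. If $\V$ is incoherent, then $L(\frac12,\pi\times\tau)=0$. If $\V$ is
 coherent, then $L(s,\pi\times\tau)$ has even order at $s=\frac12$.
\end{lemma}
{\bf Proof:} In the first case $E(g,0,\Phi)=0$ on $U_3(\A)$, so $\cL(0)h(0)=0$.

In the second case, let $M(s):I(s)\to I(-s)$ be the intertwining operator for $U_3(\A)$. It is
holomorphic at $0$, and $E(g,s,\Phi)=E(g,-s,M(s)\Phi)$. The irreducible module $\cR(\V)$ occurs
once in $I(0)$, so $M(0)$ acts on it by a scalar. By the Siegel--Weil formula \cite{Ic} for the
global definite space underlying $\V$, the map $\Phi\mapsto E(\cdot,0,\Phi)$ is non-zero on
$\cR(\V)$. Hence the scalar is $1$.

Thus $M(s)\Phi$ is a holomorphic section, spherical outside $\Sigma$, with the same value as
$\Phi$ at $s=0$. Applying (\ref{basic}) to both sides of the functional equation gives
$$
 \cL(s)h(s)=\cL(-s)h^*(s),\qquad h^*(0)=h(0)\neq0.
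$$
So $\cL(s)/\cL(-s)\to1$ as $s\to0$, and the order of $\cL$ is even. The denominator of $\cL$ is
finite and non-zero at $0$.\qed

\noindent{\bf Proof of Theorem 2:} Formula (\ref{main}) is Lemma \ref{derivative}. Make a good
choice. Since the order is odd, Lemma \ref{sign} shows that $\V$ is incoherent. Therefore the
chosen section is $\Phi_\cK$ for an arithmetic kernel $\cK$. The denominator in (\ref{main})
lies in $\pi^6\bar\Q^\times$, and $\prod Z_v(0)\in\pi^{5+e-k_1-k_2}\bar\Q^\times$. Since
$k_1+k_2+1-e=(k_1+k_2+l+5)/2$, we obtain (\ref{main-alg}).\qed

\noindent{\bf Proof of Theorem 3:} Let $\V$ be any incoherent family, and use Theorem
\ref{main-local} iii). Since $\det V_\infty>0$,
$$
 \prod_p\sigma_p=\prod_p\epsilon_p(-1)\,\prod_p\epsilon_p(\det V_p)=(-1)(-1)=1.
$$
So the choice is good. Lemma \ref{sign} gives $L(\frac12,\pi\times\tau)=0$, and (\ref{main}) and
(\ref{main-alg}) follow as before, now with $u\in P_2(\A_f)$.

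Let $k_1=k_2=l=3$. Then $\cK=u\cK_\varphi$, and the exponent in (\ref{main-alg}) is $7$. By
strong approximation for $\SSp_4\times\SL_2$, the period $\cP$ is a finite sum of rational
multiples of classical Petersson products. The terms are indexed by classes of the pair
$(\mu(g),\det(g)/\mu(g))$. These classes are represented by the elements
$$
 \bar z\cdot m(\diag(z,z,z'))\in\iota(G'(\A_f)^+),
$$
and by Dirichlet's theorem the ideles $z,z'$ can be taken trivial at the non-split primes. By
(\ref{split-translate}) and (\ref{rational-translate}), the kernel in each term is an algebraic
multiple of a $P_2(\Q)$-translate of a series $\Theta_{\varphi'}$ with $\varphi'\in\cS$. Writing
$\varphi'$ as a sum of products gives series of the form (\ref{heights}). The translates of
$\phi$ and $f$ are again algebraic, and we absorb the algebraic constants into them. This proves
(\ref{classical}).\qed

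\section{Existence of Bessel models}\label{exist-sec}
The passage to half-integral weight below follows the method of Saha \cite{Sa2}. The reduction
to primitive matrices is an argument of Zagier.

\begin{proposition}\label{existence}
 Let $\pi$ satisfy Assumption 1, and suppose that every $\pi_p$ is generic. Then Assumption 2
 holds for infinitely many $L$ in which $2$ splits. If $k_1=k_2$, then for these $L$ the
 character $\Lambda$ can be chosen unramified at all non-split primes. In that case, for each
 odd $l$ satisfying (\ref{range}), there are characters $\chi$ of arbitrarily high conductor
 satisfying (\ref{heegner}).
\end{proposition}
{\bf Proof:} Let $\Sigma_0$ be a finite set of primes containing $2$ and the primes where $\pi$
ramifies. Let $\mathcal V$ be the space of classical forms coming from vectors of $\pi$ that are
spherical outside $\Sigma_0$. Say that $T$ \emph{occurs} if the coefficient $a(T)$ is non-zero
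for some form in $\mathcal V$. The set of such $T$ is stable under $\SL_2(\Z)$ and under scaling
by positive $\Sigma_0$-units.

\emph{The field.} A generic $\pi_p$ has a split Bessel functional \cite{RS}. Averaging a suitable
vector against the corresponding character over a large compact subgroup of $U(\Q_p)$ gives a
non-zero vector whose Fourier coefficients involve only forms that are split over $\Q_p$. Doing
this at all $p\in\Sigma_0$, we find an occurring $T$ such that all $p\in\Sigma_0$ split in
$L=\Q(\sqrt{-\det T})$. This gives Assumption 2 for some $\Lambda$. Enlarging $\Sigma_0$ gives
infinitely many $L$. From now on let $k_1=k_2=k$.

\emph{A primitive matrix.} Among the occurring $T$ with field $L$, choose one for which the part
of $\det T$ prime to $\Sigma_0$ is minimal. Suppose that $T=pT'$ with $p\notin\Sigma_0$ and $T'$
integral at $p$. The Hecke operator $T(p)$ acts on $\mathcal V$ by a scalar. Its formula at the
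index $T'$ expresses the $T$-th coefficient of any form in $\mathcal V$ through coefficients of
forms in $\mathcal V$ at indices with field $L$ and determinant $\det T'$ or $p^{-2}\det T'$.
These vanish by minimality, a contradiction. So we may take $T$ integral and primitive. After a
change of basis, its lower right entry $m$ is prime to its discriminant. Then every prime factor
of $m$ splits in $L$.

\emph{The conductor.} Fix a principal level $N_0$, supported on $\Sigma_0$, at which $T$ occurs.
For forms of this level in $\mathcal V$ and $r\in N_0^{-1}\Z$, consider
$$
 \sum_n a\big(\mat n{r/2}{r/2}m\big)\,e^{2\pi iN_0^2(4nm-r^2)z}.
$$
These are rescaled theta components of the $m$-th Fourier--Jacobi coefficient. They are cusp forms
of weight $k-\frac12$ on $\Gamma_1(N_1)$, where $N_1=(4mN_0^2)^2$ has only split prime factors.
By the transformation law of theta functions, their span is stable under the diamond operators.
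So it contains a form $g$ with a character and with a non-zero coefficient at some index $Dc^2$.

Let $\mathcal D$ be the set of $Dc^2$ such that all prime factors of $c$ split. We claim that $g$
has a non-zero coefficient in $\mathcal D$. Write $g=\sum g_i$, where the $g_i$ are eigenforms of
all $T(p^2)$, $p\nmid N_1$, with distinct systems of eigenvalues. Some $g_i$ has a non-zero
coefficient at $Dc^2$. By the Hecke relations \cite{Sh1}, it also has one at $Dc_0^2\in\mathcal D$,
where $c_0$ is the $N_1$-part of $c$.

Each system of eigenvalues belongs to a cusp form of weight $2k-2$ and level dividing $N_1$
\cite{Sh1}, \cite{Ci}. If two systems agree at all split $p\nmid N_1$, then the two Galois
representations agree over $L$. They are then equal or differ by the twist $\epsilon$. The twist
is impossible, since both are unramified at the primes dividing $D$. Hence $g_i$ is obtained from
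$g$ by a polynomial in the $T(p^2)$ with $p$ split. These operators preserve the property of
vanishing on $\mathcal D$. This proves the claim.

Thus some $T$ with field $L$ occurs that is half-integral, with fundamental discriminant, at every
non-split $p$. At such $p$ the units of $L_p$ lie in $T_T\cap H(\Z_p)$, where $T_T$ is the torus of
$T$. The $T$-th Fourier coefficient is therefore a non-zero function on
$\A^\times L^\times\backslash\A_L^\times$ that is invariant under these units. It is also invariant
under $L_\infty^\times$, since the weight is scalar. Any character $\Lambda$ in its expansion has
the required properties, because $T$ and $S$ are equivalent under the Siegel Levi subgroup of
$H(\Q)$. At a non-split $p$, the character $\Lambda_p$ is unramified and trivial on $\Q_p^\times$,
so $\Lambda_p^2=1$.

\emph{The character $\chi$.} Let $\nu$ be a Hecke character of $L$ with $\nu_\infty(z)=(z/|z|)^j$
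that is ramified only at one split prime of $L$, where its conductor is as large as we like. Set
$\chi(z)=\Lambda(z)\nu(z/\bar z)$. At a non-split prime $z/\bar z$ is a unit, so
$\chi_p=\Lambda_p$.\qed

\end{document}
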